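\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=.8in]{geometry}

\newcommand{\eps}{\epsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\DQ}{\Delta_Q}
\newcommand{\wb}{\overline{w}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Randomly coloring planar graphs:\\ a sharp threshold at $\Delta/(2\ln\Delta)$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, to first order, how many colors are needed to sample $k$-colorings of planar graphs of maximum degree $\Delta$. Fix $\eps>0$ and a large $\Delta$. If $k\ge(1+\eps)\Delta/(2\ln\Delta)$, the Glauber dynamics mixes in polynomial time on every such graph, and the number of colorings has an FPRAS. If $4\le k\le(1-\eps)\Delta/(2\ln\Delta)$, the dynamics can need $\exp(\Omega(\sqrt n))$ steps, and there is no FPRAS unless $\mathrm{NP}=\mathrm{RP}$.

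The threshold lies a factor of two below the reconstruction threshold on trees. Between the two, most vertices of large degree can be frozen, and non-adjacent vertices can be almost forced to share a color. We group such vertices into small blocks, show that the graph of blocks is almost planar, and use this to obtain a convergent cluster expansion.
\end{abstract}

\section{Introduction}

How many colors are needed before a random proper $k$-coloring of a graph can be generated efficiently? The standard algorithm is the Glauber dynamics. Each step picks a uniformly random vertex and gives it a uniformly random color among those missing from its neighborhood. When this chain mixes in polynomial time, it also yields a fully polynomial randomized approximation scheme (FPRAS) for the number of colorings.

For general graphs of maximum degree $\Delta$, it is conjectured that $\Delta+2$ colors suffice. Jerrum \cite{Jerrum} proved rapid mixing for $k>2\Delta$ and Vigoda \cite{Vigoda} for $k>11\Delta/6$. For large $\Delta$ this has been lowered to $1.809\Delta$ by Carlson and Vigoda \cite{CV}, and recently to $(1+1/e+\eps)\Delta$ by Yang \cite{Yang}. For even $k<\Delta$, approximate counting is NP-hard \cite{GSV}.

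Planar graphs need far fewer colors. Following work of Hayes \cite{Hayes}, it was shown by Hayes, Vera and Vigoda \cite{HVV} that the mixing time is $O(n^3\log^9n)$ when $k>100\Delta/\log\Delta$ and $\Delta$ is large. They suggested that the threshold for planar graphs has order $\Delta/\log\Delta$, and that it may correspond to the reconstruction threshold on trees, which is $k=(1+o(1))\Delta/\ln\Delta$ \cite{Sly09,BVVW}. They also asked whether the mixing time is polynomial for constants $k\ll\Delta$.

For trees these questions are well understood. The mixing time is polynomial for all constants $k\ge4$ and $\Delta$ \cite{LM}, and on the complete tree its exponent starts to grow at the reconstruction threshold \cite{TVVY}. For planar graphs, Guo and Zhang \cite{GZ} recently proved that approximate counting is NP-hard for every $k\ge4$ when there is no restriction on the degrees. So some condition relating $k$ to $\Delta$ is needed.

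In this paper we find that condition. It is most simply written as a bound on $\Delta$, and the critical value is $2k\ln k$. Our main result is the following.

\begin{theorem}\label{thm:fast}
For every $\eps>0$ there is $k_0$ such that for every $k\ge k_0$ there is a constant $C$ with the following property. On every planar graph with $n\ge2$ vertices and maximum degree
\[ \Delta\le(2-\eps)\,k\ln k, \]
the Glauber dynamics for $k$-colorings has mixing time at most $n^{C}$. Moreover, the number of $k$-colorings of such graphs has an FPRAS.
\end{theorem}

The constant $2$ cannot be improved, either for the Glauber dynamics or for any other algorithm.

\begin{theorem}\label{thm:slow}
There is an absolute constant $C_0$ such that the following hold whenever $k\ge4$ and $\Delta\ge2k\ln k+C_0k$.
\begin{enumerate}[(i)]
\item For infinitely many $n$, there is an $n$-vertex planar graph of maximum degree at most $\Delta$ on which the Glauber dynamics has mixing time at least $\exp(\frac15\sqrt{n/\Delta})$.
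\item Unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial-time algorithm approximates within a factor of $2$ the number of $k$-colorings of planar graphs of maximum degree at most $\Delta$.
\end{enumerate}
\end{theorem}

Thus polynomial mixing and approximate counting on planar graphs have the same threshold,
\[ k=(1+o(1))\frac{\Delta}{2\ln\Delta}. \]
This confirms the order of magnitude suggested in \cite{HVV} and answers the question about constant $k$ and $\Delta$. It also shows that efficient sampling continues well past reconstruction. The exponent in Theorem \ref{thm:fast} depends on $k$, so the theorem concerns bounded-degree graphs. A nearly linear bound is impossible in this range, even for trees \cite{TVVY}.

Here is where the value $2k\ln k$ comes from. If $u$ and $v$ have $m$ common neighbors of degree two, then colorings in which $u$ and $v$ agree are favored by a factor $(\frac{k-1}{k-2})^m\approx e^{m/k}$. In this way colorings simulate the ferromagnetic Potts model, as is well known \cite{DGGJ,GSVY}. Each such neighbor uses up two edges, so giving a large set of vertices a single color gains at most $\Delta/(2k)$ per vertex in the exponent. It costs $\ln k$ per vertex in entropy. A neighbor shared among many vertices would be more efficient, but a planar graph has few of these. The square grid achieves the bound, and this leads to Theorem \ref{thm:slow}.

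Theorem \ref{thm:fast} has to deal with three obstacles. First, when $\Delta>(1+\eps)k\ln k$ a vertex of degree $\Delta$ is typically frozen, so the local uniformity properties used in \cite{HVV} are false. Second, two vertices with many common neighbors almost always agree. Such a pair behaves like one vertex, so it can itself serve as a common neighbor that ties another pair together, and so on to any depth. Third, a monochromatic region can be stable under small changes even though it is very unlikely.

We handle the second obstacle by merging tied vertices into blocks of bounded size and conditioning on which vertices of each block agree. After this conditioning a cluster expansion converges. (Sokal's expansion of the chromatic polynomial \cite{Sokal} needs $k=\Omega(\Delta)$. For expansions of the Potts model with many colors, see \cite{BCHPT}.) The expansion still converges if we fix the colors on what we call a closed set. We handle the other two obstacles by peeling the graph through $O(\log n)$ closed sets, losing a constant factor in the spectral gap each time. The idea of working upwards through levels comes from \cite{HVV}, and the step from one level to the next follows the martingale method of Lu and Yau \cite{LY}.

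Section \ref{sec:prelim} collects standard tools, and Section \ref{sec:blocks} constructs the blocks. In Section \ref{sec:setup} we derive Theorem \ref{thm:fast} from three lemmas, which are proved in Sections \ref{sec:decay}, \ref{sec:structural} and \ref{sec:comparison}. Section \ref{sec:slow} proves Theorem \ref{thm:slow} and can be read directly after Section \ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Notation}

Let $G=(V,E)$ be a planar graph on $n$ vertices. We write $\Omega$ for its set of proper $k$-colorings, $Z(G)=|\Omega|$, and $\pi$ for the uniform distribution on $\Omega$. For a function, $\|\cdot\|$ is the maximum absolute value. For a matrix it is the Euclidean operator norm.

\subsection{Mixing Time}

The mixing time $\Tmix$ is the least $t$ such that, from every initial coloring, the chain is within total variation distance $1/4$ of $\pi$ after $t$ steps. We use two standard bounds \cite{LPW}. The transition matrix is an average of projections, so its eigenvalues are nonnegative and $\Tmix=O(\mathrm{gap}^{-1}\,n\ln k)$. Also, if $\pi(S)\le1/2$ and the chain started from $\pi(\cdot\mid S)$ leaves $S$ in one step with probability $\Phi$, then $\Tmix\ge1/(4\Phi)$.

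\subsection{Planar Graphs}

A simple planar graph on $N$ vertices has at most $3N$ edges, and at most $2N$ if it is bipartite. By the theorem of Lipton and Tarjan \cite{LT}, for every $s\ge1$ it has a set of $O(N/\sqrt s)$ vertices whose removal leaves components with at most $s$ vertices. The next fact, which goes back to \cite{DFFV}, shows in particular that the dynamics is ergodic for $k\ge7$.

\begin{lemma}\label{lem:recolor}
If each vertex of a planar graph has a list of at least $7$ colors, then proper colorings from the lists exist, and any two are connected by changing one vertex at a time.
\end{lemma}
\begin{proof}
Remove a vertex $v$ of degree at most $5$ and use induction. Any coloring of the rest extends to $v$. While following a sequence of changes for the rest, whenever a neighbor of $v$ is about to take the color of $v$, first move $v$ to another available color. At the end give $v$ its target color.
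\end{proof}

\subsection{Cluster Expansion}

A polymer model is a finite family of \emph{polymers} $A$, each with a nonempty \emph{support} $V(A)$ in some set of sites and a real weight $w(A)$. Its partition function $\Xi$ is the sum of $\prod w(A)$ over all sets of polymers with pairwise disjoint supports. A \emph{cluster} is a sequence $\Gamma=(A_1,\dots,A_j)$ of polymers whose supports have a connected intersection graph. Put $V(\Gamma)=\bigcup V(A_i)$ and $\|\Gamma\|=\sum|V(A_i)|$. Let $w(\Gamma)$ be $\prod w(A_i)$ times the Ursell coefficient of $\Gamma$, which depends only on the intersection graph.

\begin{lemma}[Koteck\'y and Preiss \cite{KP}]\label{lem:KP}
Let $\eta,\kappa>0$. Suppose that $|w(A)|\le\wb(A)$ for all $A$, and that for every site $r$,
\[ \sum_{A:\,r\in V(A)}\wb(A)\,e^{(\eta+\kappa)|V(A)|}\le\eta . \]
Then $\Xi>0$ and $\ln\Xi=\sum_\Gamma w(\Gamma)$, and for every site $r$ we have $\sum_{\Gamma:\,r\in V(\Gamma)}|\wb(\Gamma)|\,e^{\kappa\|\Gamma\|}\le\eta$.
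\end{lemma}

\subsection{Dobrushin's Condition}

Consider a distribution on a finite product $S_1\times\dots\times S_m$. Let $\Var_l$ be the variance conditioned on all coordinates except $l$. Let $\delta_l(h)$ be the largest change in a function $h$ caused by changing coordinate $l$. The following is standard (see \cite{Wu,Hayes}); we include the short proof.

\begin{lemma}\label{lem:dob}
Suppose the distribution is proportional to $\exp(\sum_X\phi_X)$. Let $c$ be a symmetric nonnegative matrix with $\|c\|\le1/2$, such that for $j\ne l$ the entry $c_{jl}$ is at least $4\sum\|\phi_X\|$, summed over those $\phi_X$ that depend on both coordinates $j$ and $l$. Then for all functions $F$ and $h$,
\[ \Var F\le2\sum_l\E\,\Var_lF,\qquad
|\Cov(F,h)|\le\sum_l\big((I-c)^{-1}\delta(h)\big)_l\,(\E\,\Var_lF)^{1/2}. \]
\end{lemma}
\begin{proof}
Let $\E_l$ average over coordinate $l$ given the others, and let $\mathcal L=\sum_l(\E_l-I)$. Changing coordinate $j$ moves the conditional law of coordinate $l$ by at most $c_{jl}$ in total variation. Hence $\delta_j(\E_lh)\le\delta_j(h)+c_{jl}\delta_l(h)$ for $j\ne l$, while $\delta_l(\E_lh)=0$. It follows that $h_t=e^{t\mathcal L}h$ satisfies $\delta(h_t)\le e^{-t(I-c)}\delta(h)$ entrywise.

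Applied to a nonconstant eigenfunction, this shows that $-\mathcal L$ has spectral gap at least $1/2$, which is the first claim. For the second, write $\Cov(F,h)=\int_0^\infty\sum_l\E\,\Cov_l(F,h_t)\,dt$ and use $|\Cov_l(F,h_t)|\le\delta_l(h_t)(\Var_lF)^{1/2}$.
\end{proof}

\section{Blocks}\label{sec:blocks}

From here through Section \ref{sec:comparison}, we fix $\eps\in(0,1)$, take $k$ sufficiently large, and assume that all degrees in $G$ are at most $\Delta=(2-\eps)k\ln k$. Set
\[ L=4/\eps,\qquad D=\lceil\ln\ln k\rceil,\qquad \DQ=L\Delta. \]
The notations $O(\cdot)$ and $o(\cdot)$ refer to $k\to\infty$ with $\eps$ fixed, and are uniform in everything else. In particular $o(t)$ means $t\cdot o(1)$.

Given a partition $\cP$ of $V$, let $m(P,P')$ be the number of edges of $G$ between the parts $P$ and $P'$. The \emph{quotient} is the simple graph on $\cP$ in which distinct parts are adjacent if $m(P,P')>0$. For a set $K$ of parts, $\bigcup K$ is the set of vertices they contain.

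The parts we use will not be connected in $G$, so the quotient need not be planar. The following property is a substitute. Call $\cP$ \emph{almost planar} if its parts have at most $L$ vertices and there is a labeling $\chi:\cP\to\{0,1,\dots,D\}$ with this property: for each $j\in\{1,\dots,D\}$, the parts $P$ with $\chi(P)\ne j$ can be enlarged to pairwise disjoint sets $T_P\supseteq P$ that are connected in $G$. Deleting the parts labeled $j$ from the quotient then leaves a minor of $G$, which is planar.

\subsection{Basic Properties of Almost Planar Partitions}

\begin{lemma}\label{lem:sparse}
Let $\cP$ be almost planar and let $K\subseteq\cP$.
\begin{enumerate}[(a)]
\item The quotient has at most $5|K|$ edges inside $K$.
\item At most $10L|K|$ parts $W\notin K$ are adjacent in $G$ to three or more vertices of $\bigcup K$.
\item At most $15|K|$ pairs $\{P,P'\}\subseteq K$ are the exact neighborhood in $K$ of some part $W\notin K$.
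\end{enumerate}
\end{lemma}
\begin{proof}
We use only $j=1,\dots,5$. For (a), each of the five planar graphs has at most $3|K|$ edges inside $K$, and each edge survives in at least three of them.

For (b), choose three such vertices for each $W$. Assign to $W$ a value $j$ different from $\chi(W)$ and from the labels of the parts containing these vertices. For fixed $j$, contracting the sets $T_W$ gives a planar bipartite graph between these $W$ and $\bigcup K$ in which each $W$ has degree three. So at most $2|\bigcup K|\le2L|K|$ parts are assigned to $j$.

For (c), choose one $W$ for each pair, and assign to the pair a value $j\notin\{\chi(P),\chi(P'),\chi(W)\}$. The pairs assigned to $j$ form a graph on $K$ that has a planar subdivision, so there are at most $3|K|$ of them.
\end{proof}

\subsection{Construction of the Blocks}

A part $W\notin K$ is a \emph{connector} of $K$ if it is adjacent in $G$ to exactly two vertices of $\bigcup K$, and these lie in different parts $P$ and $P'$. Its weight is
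\[ \frac{\min\{m(W,P),m(W,P')\}}{k\ln k}. \]
Let $b(K)$ be the total weight of the connectors of $K$.

\begin{lemma}\label{lem:blocks}
There is an almost planar partition $\cB$ of $V$ such that $b(K)\le(1-\eps/4)(|K|-1)$ for every nonempty $K\subseteq\cB$.
\end{lemma}
\begin{proof}
Start with singletons. As long as some nonempty set $K$ of parts violates the inequality, choose an inclusion-minimal such $K$ and merge it into one part. Since $b(K)=0$ when $|K|=1$, this process terminates. We must show that the result is almost planar.

\emph{Parts stay small.} Call an ordered pair $(x,y)$ of adjacent vertices with $x\in P$ \emph{spent} if $y\in P$, or if the part containing $y$ is adjacent to at least two vertices of $P$. A spent pair remains spent after any merge. When $K$ is merged, a connector $W$ between $P$ and $P'$ accounts for $m(W,P)+m(W,P')$ newly spent pairs. So at least $2b(K)k\ln k$ pairs with $x\in\bigcup K$ become spent. By induction, each part $P$ has at least $(2-\eps/2)(|P|-1)k\ln k$ spent pairs. It has at most $(2-\eps)|P|k\ln k$ pairs in all, and therefore $|P|\le L$.

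\emph{Merged parts have many common neighbors.} Split a minimal violating set $K$ into nonempty sets $K_1$ and $K_2$. Neither violates the inequality, so the connectors of $K$ that join $K_1$ to $K_2$ have total weight more than $3/4$. Each has weight at most $L/(k\ln k)$, and $|K|\le L$. Hence some $P\in K_1$ and $P'\in K_2$ are joined by at least $k$ connectors. We may therefore refine the process to a sequence $\cP_0,\cP_1,\dots$ in which step $i$ merges two parts that have at least $k$ common neighbors in the quotient of $\cP_{i-1}$.

\emph{The labeling.} We show by induction that each $\cP_t$ is almost planar. This is clear for $t=0$. Let $t\ge1$. By Lemma \ref{lem:sparse}(a) for $\cP_{t-1}$, any $s$ parts of $\cP_t$ span at most $5(s+1)\le10s$ edges.

For $i\le t$, let $B_i\in\cP_t$ contain the two parts merged at step $i$. A \emph{candidate} for step $i$ is a part of $\cP_t$, other than $B_i$, that contains one of their common neighbors from $\cP_{i-1}$. Each step has at least $k/L-1$ candidates, all adjacent to $B_i$. Consider a set $J$ of steps, with $p$ distinct parts $B_i$ and $q$ candidates in total. Then $p\ge|J|/L$, and counting edges gives $p(k/L-1)/2\le10(p+q)$. So $q\ge D|J|$. By Hall's theorem we can give every step $D$ candidates, numbered $1,\dots,D$, with no part used twice. Label each used part by its number, and label the other parts $0$.

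Fix $j\ge1$, and for each $i\le t$ draw an arc from the $j$-th candidate of step $i$ to $B_i$. A part has one outgoing arc if its label is $j$, and none otherwise. For $\chi(P)\ne j$, let $T_P$ be the union of all parts from which $P$ can be reached, including $P$. These sets are disjoint.

We claim that every part of $\cP_i$ inside $T_P$ lies in one component of $G[T_P]$. This follows by induction on $i$: if the two parts merged at step $i$ lie in $T_P$, then so does the $j$-th candidate of that step, and it contains a part of $\cP_{i-1}$ adjacent to both. Taking $i=t$, and noting that arcs join adjacent parts, we see that $T_P$ is connected.
\end{proof}

We call the parts of $\cB$ \emph{blocks}, and write $Q$ for the quotient. Its degrees are at most $\DQ$, and $m(P,P')\le L^2$. By Lemma \ref{lem:sparse}(a) every subgraph of $Q$ has a vertex of degree at most $10$, so we can orient $Q$ with all out-degrees at most $10$. Let $N^+(P)$ and $N^-(P)$ denote the out-neighbors and in-neighbors of $P$.

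\subsection{Energy}

A \emph{term} is a pair $(W,S)$ with $W\in\cB$, $S\subseteq N^+(W)$ and $|S|\ge2$. Its weight is
\[ \omega(W,S)=\frac1{k\ln k}\cdot
\begin{cases}\min\{m(W,P),m(W,P')\}&\text{if }S=\{P,P'\},\\ 2L^2&\text{if }|S|\ge3.\end{cases} \]
The terms with a given $W$ have total weight $O(1/(k\ln k))$. The \emph{energy} $\cE(K)$ of a set $K\subseteq\cB$ is the total weight of the terms with $S\subseteq K$. For $K$ disjoint from $U$, let
\[ \cE(K\mid U)=\cE(K\cup U)-\cE(U). \]
This is the weight of the terms for which $S\subseteq K\cup U$ and $S$ meets $K$, so it increases with $U$.

By Lemma \ref{lem:sparse}(b), all but $O(|K|)$ of the blocks $W$ that contribute to $\cE(K)$ are connectors of $K$. Thus $\cE(K)\le b(K)+o(|K|)$. Since $\cE(K)=0$ when $|K|=1$, Lemma \ref{lem:blocks} gives
\begin{equation}\label{eq:energy}
\cE(K)\le(1-\eps/5)(|K|-1)\qquad\text{for all nonempty }K\subseteq\cB.
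\end{equation}

\section{Rapid Mixing: Setup}\label{sec:setup}

From now through Section \ref{sec:comparison}, $C$ denotes a constant that depends only on $k$ and $\eps$, and may change from line to line.

\subsection{Closed Sets}

Fixing the colors on an arbitrary set of blocks can create long-range order in the remainder. We now describe sets for which this does not happen. For $\psi:\cB\to[0,1]$ put
\[ M\psi(P)=\frac1D\sum_{W\in N^-(P)}\psi(W)+\frac1{D\DQ}\sum_{W\in N^+(P)}\psi(W). \]
A set $U\subseteq\cB$ is \emph{closed} if the following two conditions hold.
\begin{enumerate}[({C}1)]
\item There is $\psi:\cB\to[0,1]$ with $\psi=1$ on $U$ and $M\psi\le\psi$ outside $U$.
\item $\cE(K\mid U)\le(1-\eps/6)|K|$ for every $K$ disjoint from $U$.
\end{enumerate}
The function $\psi$ measures how strongly a block can feel $U$; it plays a role like that of the eigenvector in \cite{HVV}. The set $\cB$ is closed, and so is $\emptyset$ by \eqref{eq:energy}. By (C1),
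\begin{equation}\label{eq:few}
\text{each block outside a closed set $U$ has at most $D+10$ neighbors in $U$.}
\end{equation}

A \emph{pattern} for a block is a partition of it into independent sets of $G$. A \emph{$U$-state} consists of a proper coloring of $G[\bigcup U]$ together with a pattern for each block outside $U$. A coloring of $G$ determines a $U$-state, with the patterns given by its color classes. Let $\nu_U$ be the law of this state under $\pi$.

A \emph{move at $P$} takes one $U$-state to another by changing the color of one vertex of $P$ if $P\in U$, or the pattern of $P$ if $P\notin U$. Define
\[ \cD^U_P(f)=\sum_\xi\nu_U(\xi)\sum_{\xi'}\big(f(\xi)-f(\xi')\big)^2,\qquad \cD^U(f)=\sum_{P\in\cB}\cD^U_P(f), \]
where $\xi'$ ranges over the states obtained from $\xi$ by a move at $P$. Let $\gamma(U)$ be the least constant such that $\Var_{\nu_U}f\le\gamma(U)\cD^U(f)$ for all $f$.

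\subsection{Proof of Theorem \ref{thm:fast}}

The key to the proof is that $\nu_U$ has exponentially decaying interactions, uniformly over closed sets.

\begin{lemma}\label{lem:decay}
There is $\kappa=\kappa(k,\eps)>0$ such that for every closed $U$ and every $U$-state $\xi$, we have $\nu_U(\xi)\propto\exp(\sum_X\phi_X(\xi))$. Here $X$ ranges over connected sets in $Q$, the function $\phi_X$ depends only on the restriction of $\xi$ to $X$, and
\begin{equation}\label{eq:decay}
\sum_{X\ni P}\|\phi_X\|\,e^{\kappa|X|}\le C\qquad\text{for all }P\in\cB.
\end{equation}
When $U=\emptyset$, the matrix with zero diagonal and entries $4\sum_{X\ni P,P'}\|\phi_X\|$ has norm at most $1/2$.
\end{lemma}

The second lemma shrinks a closed set by removing many small sets that are far apart.

\begin{lemma}\label{lem:structural}
There is $s=s(k,\eps)$ such that for every $R$ there is $\theta=\theta(k,\eps,R)>0$ with the following property. Every nonempty closed set $U$ contains nonempty sets $\Lambda_1,\dots,\Lambda_m$, called \emph{cells}, such that
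\begin{enumerate}[(a)]
\item $m\ge\theta|U|$, and each cell has at most $s$ blocks;
\item distinct cells are at distance greater than $R$ in $Q$;
\item $U'=U\setminus\bigcup_l\Lambda_l$ is closed.
\end{enumerate}
\end{lemma}

The third lemma says that such a step costs only a constant factor.

\begin{lemma}\label{lem:comparison}
There is $R=R(k,\eps)$ such that, for $U$ and $U'$ as in Lemma \ref{lem:structural}, $\gamma(U)\le C(1+\gamma(U'))$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:fast}]
Applying Lemma \ref{lem:structural} repeatedly gives closed sets $\cB=U_0\supset U_1\supset\dots\supset U_h=\emptyset$ with $h\le C\ln n$. The $\emptyset$-states form a product space, so Lemmas \ref{lem:decay} and \ref{lem:dob} give $\gamma(\emptyset)\le1$. By Lemma \ref{lem:comparison}, $\gamma(\cB)\le n^C$.

The $\cB$-states are the proper colorings of $G$, and the Glauber dynamics makes each move with probability at least $1/(nk)$. Its spectral gap is therefore at least $1/(2nk\gamma(\cB))$, and the bound on $\Tmix$ follows.

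For counting we use the reduction of \cite{Jerrum}. Delete the edges of $G$ one at a time, always choosing an edge $e$ with an endpoint of degree at most $5$ in the current graph $H$. The ratio $Z(H)/Z(H-e)$ is the probability that the ends of $e$ differ in a random coloring of $H-e$, which is at least $1-1/(k-4)\ge1/2$. Each ratio can be estimated by running the dynamics on $H-e$, and multiplying the estimates gives an FPRAS.
\end{proof}

\section{Exponential Decay of Interactions}\label{sec:decay}

In this section we prove Lemma \ref{lem:decay}. Fix a closed set $U$ and a function $\psi$ as in (C1). Blocks outside $U$ are called \emph{free}.

\subsection{The Polymer Model}

Given a $U$-state $\xi$, color $U$ according to $\xi$. Color each free block independently, choosing uniformly among the colorings whose color classes form its pattern. Expectations in this section refer to this experiment.

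Let $e=PP'$ be an edge of $Q$ with $P$ free. Let $I_e$ indicate that some edge of $G$ between $P$ and $P'$ is monochromatic. Permutations of the colors act transitively on the colorings of a block with a given pattern. So the expectation $q_e$ of $I_e$, given the coloring of $P'$, depends only on the two patterns. Each vertex of $P$ has a uniform color, so $q_e\le m(P,P')/k$. Put $f_e=(q_e-I_e)/(1-q_e)$. For every coloring of $P'$, averaging over $P$ gives
\begin{equation}\label{eq:fe}
\E f_e=0,\qquad \E|f_e|=2q_e\le2L^2/k,\qquad\text{and always }|f_e|\le1.
\end{equation}
Since $1-I_e=(1-q_e)(1+f_e)$, the number of proper colorings with state $\xi$ is
\begin{equation}\label{eq:count}
\prod_{P\notin U}k(k-1)\cdots(k-|\xi_P|+1)\ \cdot\ \prod_e(1-q_e)\ \cdot\ \E\prod_e(1+f_e).
\end{equation}
Here $|\xi_P|$ is the number of classes in the pattern of $P$, and $e$ ranges over edges with a free end.

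A \emph{polymer} is a nonempty set $A$ of such edges that is connected through free blocks. Its support $V(A)$ is the set of free blocks it meets, and its weight is $w(A)=\E\prod_{e\in A}f_e$. Expanding the last factor in \eqref{eq:count} shows that it equals the partition function $\Xi$ of this polymer model. Let $\wb(A)$ be the maximum of $|w(A)|$ over all $\xi$, and let $\alpha=\eps/100$.

\begin{lemma}\label{lem:polymer}
For every free block $r$, $\ \sum_{A:\,r\in V(A)}\wb(A)\,e^{\alpha|V(A)|}\le k^{-\eps/50}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:decay}]
Apply Lemma \ref{lem:KP} with parameters $\eta=k^{-\eps/50}$ and $\alpha/2$, and take logarithms in \eqref{eq:count}. We obtain summands attached to single blocks, to edges of $Q$, and to clusters. Assign a cluster $\Gamma$ to the set $X$ of all blocks met by its edges. This set is connected, and $|X|\le(D+11)\|\Gamma\|$ by \eqref{eq:few}. If $P\in X$, then $V(\Gamma)$ contains $P$ or a neighbor of $P$. So \eqref{eq:decay} holds with $\kappa=\alpha/(2D+22)$.

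Now let $U=\emptyset$. The clusters contribute a symmetric matrix with row sums $O(\eta)$. The edges contribute at most $8L^2/k$ times the adjacency matrix of $Q$. The adjacency matrix of the orientation has row sums at most $10$ and column sums at most $\DQ$, so that of $Q$ has norm at most $2\sqrt{10\DQ}$. Both contributions have norm $o(1)$.
\end{proof}

It remains to prove Lemma \ref{lem:polymer}. We find in each polymer a \emph{core} that can be described cheaply, sum over the polymers with a given core, and then count the cores.

\subsection{The Core of a Polymer}

Call a block of $V(A)$ \emph{grounded} if an edge of $A$ joins it to $U$. Let $g=1$ if $A$ has a grounded block, and $g=0$ otherwise. We regard $V(A)$ as a connected graph, using the edges of $A$ between free blocks.

Suppose this graph has a bridge $e$ with no grounded block on one side, and let $P$ be the end of $e$ on that side. The product of the factors inside that side is invariant under permuting the colors. Its expectation given the coloring of $P$ is therefore a constant, and averaging $f_e$ over $P$ gives $w(A)=0$. So we may assume that
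\begin{equation}\label{eq:bridge}
\text{every bridge of $V(A)$ has a grounded block on each side.}
\end{equation}

A step from a free block $P$ to an adjacent free block $P'$ is \emph{cheap} if $P'\in N^+(P)$ or $\psi(P')>k^{-2/3}\psi(P)$. By (C1), there are at most $10+Dk^{2/3}\le k^{3/4}$ cheap steps from any block. There are two ways to find cheap steps.
\begin{enumerate}[(S1)]
\item A path on $j\ge2$ free blocks has at least $\lfloor j/2\rfloor\ge(j+1)/6$ cheap steps in one of its two directions.
\item A path $P_0,\dots,P_j$ of free blocks, with $j\ge2$ and $P_j$ adjacent to $U$, has at least $j/6$ cheap steps.
\end{enumerate}
Statement (S1) holds because each edge follows the orientation in one of the two directions. For (S2), note that by (C1) every step multiplies $\psi$ by at most $D\DQ\le k^{1.01}$, and that $\psi(P_j)\ge k^{-1.01}$. A step that is not cheap multiplies $\psi$ by at most $k^{-2/3}$. Since $\psi(P_0)\le1$, the number $x$ of cheap steps satisfies $1.01(x+1)\ge\frac23(j-x)$. This gives $x\ge1$ when $j=2$, and $x\ge j/6$ when $j\ge3$.

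Call a set $K$ with $r\in K\subseteq V(A)$ \emph{good} if it contains a grounded block when $g=1$, and it has a spanning tree in $A$ whose number $x$ of cheap steps, directed away from $r$, satisfies
\begin{equation}\label{eq:good}
x+g\ge|K|/6.
\end{equation}
Good sets exist. If $g=1$, take a path from $r$ to a grounded block, and use (S2) if it has at least two steps. If $g=0$, then $r$ lies on a cycle by \eqref{eq:bridge}, and we apply (S1) to the rest of that cycle. Choose a maximal good set $K$ and call it the \emph{core} of $A$.

\begin{lemma}\label{lem:core}
Each $W\in V(A)\setminus K$ has at least two neighbors in $A$. They all lie in $K\cup U$, and at least one lies in $K$.
\end{lemma}
\begin{proof}
Suppose that a component $Y$ of $V(A)\setminus K$ has at least two blocks, and let $W\in Y$ be joined to $K$. We enlarge $K$ to a bigger good set, which is a contradiction.

If another block of $Y$ is joined to $K$, add a path in $Y$ between it and $W$, in the direction given by (S1). If another block of $Y$ is grounded, add a path in $Y$ from $W$ to it, and apply (S2) with $P_0\in K$. Otherwise, by \eqref{eq:bridge}, an edge of $Y$ at $W$ lies on a cycle. This cycle stays in $Y$, because $W$ is the only way out of $Y$. Add $W$ and then the rest of the cycle, in the direction given by (S1). In each case the number of new cheap steps is at least a sixth of the number of new blocks.

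So each component is a single block $W$. It is joined to $K$, and it has a second edge by \eqref{eq:bridge}.
\end{proof}

\subsection{Polymers with a Given Core}

Fix $g$ and $K$, and let $t=|K|$. Write $\cE_g$ for $\cE(K\mid U)$ if $g=1$, and for $\cE(K)$ if $g=0$. By Lemma \ref{lem:core}, a polymer with core $K$ is determined by its set $A_K$ of edges inside $K\cup U$ and by the neighbor sets $S_W$ of its other blocks $W$. Averaging over each such $W$ first, we get
\[ |w(A)|\le\E\prod_{e\in A_K}|f_e|\ \cdot\prod_{W\in V(A)\setminus K}\beta(W,S_W), \]
where $\beta(W,S)$ is the maximum of $|\E\prod_{P\in S}f_{WP}|$ over all patterns and all colorings of $S$.

In the first factor, keep only a spanning tree of $K$, together with one edge to $U$ if $g=1$. Averaging from the leaves inwards bounds it by $(2L^2/k)^{t-1+g}$, by \eqref{eq:fe}. By Lemma \ref{lem:sparse}(a) and \eqref{eq:few}, there are at most $2^{(D+15)t}=k^{o(t)}$ choices for $A_K$.

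Summing over the sets $S_W$, with a factor $e^\alpha$ for each block used, gives at most
\[ \prod_{W\notin K\cup U}\Big(1+e^\alpha\sum_S\beta(W,S)\Big). \]
Here $S$ ranges over the sets of at least two neighbors of $W$ that meet $K$ and lie in $K\cup U$ (in $K$, if $g=0$).

Call a block $W\notin K\cup U$ adjacent to $K$ \emph{exceptional} if it has an in-neighbor in $K\cup U$. At most $10t$ blocks have an in-neighbor in $K$. Any other exceptional block has $\psi(W)\ge1/D$ and lies in $N^-(P)$ for some $P\in K$, so by (C1) there are at most $D^2t$ of them. By Lemma \ref{lem:sparse}(a) and \eqref{eq:few}, the exceptional blocks have $O(D^3t)$ edges to $K\cup U$. Since $\beta\le1$, they contribute a factor $2^{O(D^3t)}=k^{o(t)}$.

For all other $W$, the pair $(W,S)$ is a term, and we claim that
\[ \beta(W,S)\le(1+o(1))\,\omega(W,S)\ln k. \]
For $|S|\ge3$ this follows from \eqref{eq:fe}. For two edges $e$ and $e'$ at $W$, it follows from
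\[ |\E f_ef_{e'}|=\frac{|\Cov(I_e,I_{e'})|}{(1-q_e)(1-q_{e'})}\le(1+o(1))\min\{q_e,q_{e'}\}. \]
Altogether, the polymers with the given $g$ and $K$ contribute at most
\begin{equation}\label{eq:givencore}
k^{-(t-1+g)+(1+o(1))e^\alpha\cE_g+o(t)}
\end{equation}
to the sum in Lemma \ref{lem:polymer}.

Next we bound $\cE_g$. Call a pair of free blocks \emph{heavy} if they have at least $k$ common in-neighbors. The components of $K$ under heavy pairs are its \emph{clumps}. A free block is \emph{exposed} if at least $k$ of its in-neighbors have an out-neighbor in $U$. A clump is \emph{exposed} if $g=1$ and it contains an exposed block. Let $u$ be the number of clumps that are not exposed.

Consider the terms $(W,S)$ for which $S$ meets two clumps. Only $O(t)$ blocks $W$ lie in $K$ or have three neighbors in $K$, by Lemma \ref{lem:sparse}(b). Every other $W$ that occurs is a common in-neighbor of a pair that is not heavy, and there are at most $15t$ such pairs by Lemma \ref{lem:sparse}(c). So $O(kt)$ blocks $W$ occur, and these terms have total weight $o(t)$.

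The remaining terms meet a single clump $Y$. If $Y$ is exposed, they have weight at most $(1-\eps/6)|Y|$ by (C2). If it is not, they have weight at most $\cE(Y)+o(|Y|)$, and \eqref{eq:energy} applies. Hence $\cE_g\le(1-\eps/6)(t-u)+o(t)$. By the choice of $\alpha$, the quantity \eqref{eq:givencore} is at most
\begin{equation}\label{eq:corebound}
k^{-(t-1+g)+(1-\eps/7)(t-u)+o(t)}.
\end{equation}

\subsection{Counting Cores}

Each free block is in at most $10\DQ/k=k^{o(1)}$ heavy pairs. Put $\lambda=k/(D^2\DQ)=k^{-o(1)}$. By (C1), every $W\in N^-(P')$ has $\psi(W)\ge\psi(P')/(D\DQ)$. Applying (C1) again, $\psi(P)\ge\lambda\psi(P')$ for a heavy pair $P,P'$, and $\psi(P)\ge\lambda$ for an exposed block $P$. So every block in an exposed clump of size $y$ has $\psi\ge\lambda^y$. A free block has at most $10+D\lambda^{-y}=k^{o(y)}$ neighbors with this property.

\begin{proof}[Proof of Lemma \ref{lem:polymer}]
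We encode each core $K$ by a labeled tree. Start with a spanning tree satisfying \eqref{eq:good}. In each clump choose a block of least depth, its \emph{entry}; the root $r$ is the entry of its clump. Let each entry other than $r$ keep its parent, and attach the other blocks of its clump to it by a tree of heavy pairs. The result is again a tree rooted at $r$, because the parent of an entry lies in a clump whose entry has smaller depth.

Label a block \emph{heavy} if it is not an entry, and \emph{exposed} if it is the entry of an exposed clump. Label any other block \emph{cheap} if it is reached from its parent by a cheap step, and \emph{plain} otherwise. Exactly $t-u$ blocks are labeled heavy or exposed. At least $x$ blocks other than $r$ are not plain.

There are at most $16^t$ labeled ordered rooted trees with $t$ nodes. Fix one; it determines the sizes of the clumps. We choose the blocks one at a time, parents first. We also distribute \eqref{eq:corebound} over the nodes: each node other than the root takes a factor $k^{-1}$, the root takes $k^{-g}$, and each heavy or exposed node takes a further $k^{1-\eps/7}$. For nodes other than the root, the outcome is as follows.
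\begin{center}
\begin{tabular}{lll}
label & choices, given the parent & choices times factor\\ \hline
plain & $\DQ$ & $k^{o(1)}$\\
cheap & $k^{3/4}$ & $k^{-1/4}$\\
heavy & $k^{o(1)}$ & $k^{-\eps/7+o(1)}$\\
exposed, in a clump of size $y$ & $k^{o(y)}$ & $k^{-\eps/7+o(y)}$
\end{tabular}
\end{center}
The root contributes at most $k^{-g\eps/7}$. By \eqref{eq:good}, the product is at most
\[ k^{-(x+g)\eps/7+o(t)}\le k^{-\eps t/42+o(t)}. \]
Summing over the labeled trees, over $g$, and over $t\ge1$ gives at most $k^{-\eps/50}$.
\end{proof}

\section{Proof of Lemma \ref{lem:structural}: Structural Lemma}\label{sec:structural}

We discard a few blocks of $U$, cut the rest into small pieces, and find a cell in a constant fraction of the pieces.

\emph{Blocks that must stay.} Start from the indicator function of $U$, and repeatedly replace $\psi$ by $M\psi$ outside $U$. The iterates increase, and they are bounded by any function satisfying (C1). So their limit $\psi$ satisfies (C1), with $M\psi=\psi$ outside $U$. The columns of $M$ sum to at most $11/D$, and therefore
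\[ \|\psi\|_1\le|U|+\|M\psi\|_1\le|U|+(11/D)\|\psi\|_1 . \]
Thus $\|M\psi\|_1\le22|U|/D$, and at most $22|U|/D$ blocks have $M\psi>1$.

\emph{Pieces.} By averaging and \eqref{eq:energy}, there is a label $j\ge1$ such that at most $2|U|/D$ blocks of $U$ have label $j$, and the terms $(W,S)$ with $S\subseteq U$ and $\chi(W)=j$ have total weight at most $2|U|/D$. Let $Q'$ be the subgraph of $Q$ induced by the blocks of $U\cup N^-(U)$ whose label is not $j$. It is planar and has at most $2\DQ|U|$ vertices. So, for a suitable $s=s(k,\eps)$, it has a set $X_0$ of at most $|U|/D$ vertices whose removal leaves components of size at most $s$.

Let $X$ consist of the blocks of $U$ that have $M\psi>1$, have label $j$, or lie in $X_0\cup N^+(X_0)$. Then $|X|=o(|U|)$. Partition $U\setminus X$ into \emph{pieces} $Y_1,Y_2,\dots$ according to the components of $Q'-X_0$.

Consider a term $(W,S)$ with $S\subseteq U$. If $\chi(W)\ne j$ and $S$ misses $X$, then $W\notin X_0$, and $S$ lies in a single piece. The terms containing any given block have total weight $O(\DQ/(k\ln k))=O(1)$. So the terms not inside a single piece have total weight $o(|U|)$, and each meets at most $10$ pieces. Using \eqref{eq:energy},
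\begin{equation}\label{eq:pieces}
\sum_l\cE(Y_l\mid U\setminus Y_l)\le\cE(U)+o(|U|)\le(1-\eps/5+o(1))|U|.
\end{equation}

\emph{Cells.} Define the \emph{surplus} of $\Lambda\subseteq U$ to be $(1-\eps/6)|\Lambda|-\cE(\Lambda\mid U\setminus\Lambda)$. By \eqref{eq:pieces}, the surpluses of the pieces add up to at least $\eps|U|/40$. Each is at most $s$, so at least $\eps|U|/(40s)$ pieces have positive surplus. In each of these, choose a subset $\Lambda_l$ of maximum surplus. It is nonempty. For $K\subseteq\Lambda_l$, comparing the surpluses of $\Lambda_l$ and $\Lambda_l\setminus K$ gives
\begin{equation}\label{eq:cell}
\cE(K\mid U\setminus\Lambda_l)\le(1-\eps/6)|K|.
\end{equation}
Each $\Lambda_l$ is within distance $R$ of at most $s(\DQ+1)^R$ others. A greedy choice therefore gives a subfamily satisfying (a) and (b), and we take these sets as the cells.

It remains to check that $U'$ is closed. The same $\psi$ satisfies (C1), because $M\psi\le1=\psi$ on the cells. For (C2), let $K$ be disjoint from $U'$. Add to $U'$ the sets $K\cap\Lambda_l$ one at a time, and then $K\setminus U$. Since $\cE(\,\cdot\mid\cdot\,)$ increases in its second argument,
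\[ \cE(K\mid U')\le\sum_l\cE(K\cap\Lambda_l\mid U\setminus\Lambda_l)+\cE(K\setminus U\mid U)\le(1-\eps/6)|K|, \]
by \eqref{eq:cell} and (C2) for $U$. \qed

\section{Comparison Argument Between Levels}\label{sec:comparison}

Here we prove Lemma \ref{lem:comparison}. Write $\nu=\nu_U$, $\nu'=\nu_{U'}$ and $\cD=\cD^U$, and let $\phi_X$ be given by Lemma \ref{lem:decay} for $U$. For distinct cells, let $c_{jl}$ be $4\sum\|\phi_X\|$, summed over the sets $X$ that meet both $\Lambda_j$ and $\Lambda_l$. Let $c_{ll}=0$. These sets $X$ have more than $R$ blocks, so by \eqref{eq:decay} the row sums of $c$ are at most $Cs\max_{t>R}te^{-\kappa t}$. Choose $R\ge2$ so that this is at most $1/2$.

A $U$-state consists of a $U'$-state $\zeta$ and a coloring of each cell. Cells are not adjacent to each other, so given $\zeta$ these colorings range over a product $\prod_lS_l(\zeta)$. The set $S_l(\zeta)$ depends only on the patterns in $\Lambda_l$ and on the colors of the adjacent blocks of $U'$. Lemma \ref{lem:dob} applies with the matrix $c$ to the conditional distribution given $\zeta$. It also applies if we condition on one cell as well.

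\subsection{Local Changes}

For a block $B$, let $Y(B)$ consist of $B$ and the cell within distance one of $B$, if there is one. There is at most one, since $R\ge2$. By \eqref{eq:decay}, two $U$-states that agree outside $Y(B)$ have probabilities within a factor $C$ of each other.

Call two such states \emph{$B$-close} if $B$ lies in a cell, or if their restrictions to $B$ differ in at most one vertex color or one pattern. We claim that
\begin{equation}\label{eq:local}
\sum_{\xi,\xi'\ B\text{-close}}\nu(\xi)\big(f(\xi)-f(\xi')\big)^2\le C\sum_{P\in Y(B)}\cD_P(f).
\end{equation}
At most $C$ states agree with a given one outside $Y(B)$. So by the Cauchy--Schwarz inequality, it is enough to connect $\xi$ to $\xi'$ by moves in $Y(B)$.

By \eqref{eq:few} for $U'$, each vertex of the cell has at most $L(D+10)$ neighbors in $\bigcup U'$. By Lemma \ref{lem:recolor}, we can therefore pass between any two colorings of the cell that are compatible with the colors on $U'$, and one of these colorings avoids any two prescribed colors. If $B\in U'$ and one of its vertices has to change color, first recolor the cell to avoid both the old and the new color. Then change that vertex and recolor the cell again. If $B\notin U$, its pattern can be changed at any time. This proves \eqref{eq:local}.

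Taking $B\in\Lambda_l$ in \eqref{eq:local}, and writing $\Var_l$ for the variance given everything except the colors on $\Lambda_l$, we obtain
\begin{equation}\label{eq:cellvar}
\sum_l\E_\nu\Var_lf\le C\,\cD(f).
\end{equation}

\subsection{Proof of Lemma \ref{lem:comparison}}

Let $g(\zeta)=\E_\nu[f\mid\zeta]$. By Lemma \ref{lem:dob} and \eqref{eq:cellvar},
\[ \Var_\nu f=\E\,\Var(f\mid\zeta)+\Var_{\nu'}g\le C\,\cD(f)+\gamma(U')\,\cD^{U'}(g). \]
It therefore suffices to show that $\cD^{U'}(g)\le C\,\cD(f)$.

Let $\zeta$ and $\zeta'$ differ by a move at $B$. Write $x$ for the coloring of the cell in $Y(B)$, omitted if there is no such cell, and $y$ for the coloring of all the other cells. The set of possible $y$ is the same for $\zeta$ and $\zeta'$. For $x$ compatible with $\zeta$ and $x'$ compatible with $\zeta'$, let $\rho$ and $\rho'$ be the laws of $y$ given $(\zeta,x)$ and $(\zeta',x')$. Put $F(y)=f(\zeta,x,y)$, $F'(y)=f(\zeta',x',y)$ and $h=\rho'/\rho$. Then $g(\zeta)-g(\zeta')$ is a convex combination, over $x$ and $x'$, of the quantities
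\begin{equation}\label{eq:split}
\E_\rho F-\E_{\rho'}F'=\E_\rho\big[h\,(F-F')\big]-\Cov_\rho(F,h).
\end{equation}

Only the sets $X$ that meet $Y(B)$ affect $h$. So \eqref{eq:decay} gives $h\le C$ and $\delta_l(h)\le C\,J(B,l)$, where $J(B,l)$ is the sum of $\|\phi_X\|$ over the sets $X$ that meet both $Y(B)$ and $\Lambda_l$. Each block belongs to at most $C$ of the sets $Y(B)$. Hence, again by \eqref{eq:decay}, all row and column sums of $J$ are at most $C$. The same is then true of $a=J(I-c)^{-1}$.

Deleting a row and column of $c$ does not increase any entry of $(I-c)^{-1}=\sum_ic^i$. So by Lemma \ref{lem:dob} and the Cauchy--Schwarz inequality, the square of \eqref{eq:split} is at most
\[ C\,\E_\rho(F-F')^2+C\sum_la(B,l)\,\E_\rho\Var_lF, \]
where $l$ ranges over the cells outside $Y(B)$.

Multiply by $\nu'(\zeta)$, which is at most $C\nu(\zeta,x)$, and sum over $x$, $x'$, $\zeta$, $\zeta'$ and $B$. For given $\zeta$ and $B$ there are at most $C$ choices of $\zeta'$ and $x'$, and the states $(\zeta,x,y)$ and $(\zeta',x',y)$ are $B$-close. Thus \eqref{eq:local} and \eqref{eq:cellvar} give
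\[ \cD^{U'}(g)\le C\sum_B\sum_{P\in Y(B)}\cD_P(f)+C\sum_l\Big(\sum_Ba(B,l)\Big)\E_\nu\Var_lf\le C\,\cD(f). \]
This proves Lemma \ref{lem:comparison} and completes the proof of Theorem \ref{thm:fast}. \qed

\section{Graphs of Large Degree}\label{sec:slow}

In this section we prove Theorem \ref{thm:slow}. Assume that $k\ge4$ and $\Delta\ge2k\ln k+C_0k$. The constants in $O(\cdot)$ are now absolute.

\subsection{The Gadget}

Let $N\ge k$ and $m=\lfloor\Delta/4\rfloor$. Form $G_N$ from the $N\times N$ grid by replacing each edge with $m$ paths of length two. This graph is planar, has at most $\Delta N^2$ vertices, and has maximum degree at most $\Delta$. Grid vertices on the boundary have degree at most $3m$.

In a random coloring $\sigma$ of $G_N$, the colors of the grid vertices have law proportional to
\[ \prod_{xy}\big(1+v\,\mathbf 1[\sigma(x)=\sigma(y)]\big),\qquad\text{where }1+v=\Big(\frac{k-1}{k-2}\Big)^m\ge e^{m/k}\ge e^{C_0/4-1}\sqrt k. \]
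This is the Potts model well inside its ordered phase, which begins at $v=\sqrt k$ \cite{BDC}. We need only a direct contour estimate.

Expanding the product gives the Edwards--Sokal description \cite{ES}. Choose a set $F$ of \emph{closed} grid edges with probability proportional to $v^{-|F|}k^{z(F)}$, where $z(F)+1$ is the number of components formed by the other, \emph{open}, edges. Then give each component an independent uniform color. By planar duality, $z(F)$ is the cycle rank of the set of dual edges of $F$.

A \emph{contour} is a nonempty set $A$ of grid edges that is connected when edges on a common inner face are regarded as adjacent. Its support is the set of inner faces that have an edge in $A$. The set $F$ splits into contours with disjoint supports. Their duals share at most the outer face, so $z$ is additive over them. We thus have a polymer model with weights $w(A)=v^{-|A|}k^{z(A)}$.

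Suppose $A$ has $e$ edges and its support has $f$ faces. In each row of faces, compare the number of vertical edges of $A$ with the number of faces in the support, and do the same for columns.
\begin{itemize}
\item If $A$ has no boundary edge, the edges are fewer than the faces in every row and column that meets the support. So $e\le2f-2$, and $z(A)=e-f+1\le e/2$.
\item Otherwise, the edges outnumber the faces by at most one, and only when all $N-1$ faces of the row or column are in the support. So $e\le2fN/(N-1)$, and $z(A)=e-f\le e/2+e/(2N)$.
\end{itemize}
In both cases $w(A)\le(2\sqrt k/v)^{e}$. There are $2^{O(e)}$ contours with $e$ edges and a given face in their support. Hence, if $C_0$ is large enough, Lemma \ref{lem:KP} applies with $\eta=\kappa=1$. A given contour occurs with probability at most its weight, so
\begin{equation}\label{eq:peierls}
\Pr[\text{some contour has more than $\ell$ faces in its support}]\le N^2e^{-\ell}.
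\end{equation}

\subsection{Slow Mixing}

\begin{proof}[Proof of Theorem \ref{thm:slow}(i)]
Let $N$ be a large multiple of $3$. Let $\Omega_a$ be the set of colorings of $G_N$ in which the grid has both a left-right and a top-bottom crossing in color $a$. These sets are disjoint, so $\pi(\Omega_1)\le1/k$ by symmetry. Call a coloring \emph{robust} if some color has two vertex-disjoint crossings in each direction.

Consider the four strips of width $N/3$ along the sides of the grid. If one of them has no open crossing in the long direction, then a dual path of closed edges crosses it in the short direction. This gives a contour with at least $N/3-1$ faces in its support. Otherwise the four open crossings lie in one component, and the coloring is robust. By \eqref{eq:peierls}, a coloring fails to be robust with probability at most $N^2e^{-N/4}$. In particular $\pi(\Omega_1)\ge1/(2k)$.

A robust coloring in $\Omega_1$ stays in $\Omega_1$ after any change at one vertex. So $\Phi\le2kN^2e^{-N/4}$ for this set, and $\Tmix\ge e^{N/5}\ge\exp(\frac15\sqrt{n/\Delta})$ for large $N$.
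\end{proof}

\subsection{Hardness of Counting}

We use $G_N$ to simulate a vertex of unbounded degree. Using the phase of a gadget as a spin is the method of Sly \cite{Sly10}; it was applied to planar graphs in \cite{GJM}. The problem we reduce from is supplied by the following result.

\begin{theorem}[Guo and Zhang {\cite[Theorem 2]{GZ}}]\label{thm:GZ}
For every $k\ge4$, if there is an FPRAS for the number of $k$-colorings of planar graphs, then $\mathrm{NP}=\mathrm{RP}$.
\end{theorem}

Given integers $s$ and $\ell\ge k$, let $N=10\ell(s+1)$. Mark $s$ \emph{terminals} on the bottom row of the grid, at positions $10\ell,20\ell,\dots,10\ell s$.

\begin{lemma}\label{lem:terminals}
There is $p\in[p_0,1]$, where $p_0>0$ is an absolute constant, such that the colors of the terminals are within total variation distance $O(s4^sN^2e^{-\ell})$ of the following distribution. Choose a uniform color, the \emph{phase}. Then each terminal independently takes the phase with probability $p$, and a fresh uniform color otherwise.
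\end{lemma}
\begin{proof}
By \eqref{eq:peierls}, we may restrict the polymer model to contours with at most $\ell$ faces in their support. The bounding rectangle of such a contour $A$ has sides of length at most $\ell$, so the vertices outside it are connected to one another. Say that $A$ \emph{cuts off} a vertex if deleting $A$ separates that vertex from them.

If two vertices lie in different open components, they are separated by a minimal cut of closed edges. This cut is a dual cycle, so it lies in a single contour, and that contour cuts off one of the two vertices. Hence the terminals that are not cut off all lie in one component. A terminal that is cut off shares its component with no other terminal. It remains to show that the terminals are cut off almost independently.

For a set $I$ of terminals, the probability that none is cut off is a ratio of two partition functions. By Lemma \ref{lem:KP} it equals $\exp(-\sum w(\Gamma))$, summed over the clusters that contain a contour cutting off a terminal of $I$. Clusters with $\|\Gamma\|>\ell$ contribute at most $N^2e^{-\ell}$ to this sum in absolute value. Any other cluster lies within distance $\|\Gamma\|$ of the terminal in each coordinate. It therefore involves only one terminal and does not reach the other three sides of the grid.

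By translation invariance, the sum over these small clusters is the same number $\mu$ for each terminal, and $|\mu|\le\sum_jO(j^2)e^{-j}=O(1)$. Put $p=\min\{1,e^{-\mu}\}$. The probability in question is then $p^{|I|}+O(sN^2e^{-\ell})$, and the lemma follows by inclusion-exclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slow}(ii)]
On any class of graphs closed under disjoint union, a factor $2$ approximation gives an FPRAS: apply it to many copies of the input and take a root. So suppose that we have an FPRAS for planar graphs of maximum degree at most $\Delta$. By Theorem \ref{thm:GZ}, it suffices to approximate $Z(H)$ within a factor of $2$ for an arbitrary planar graph $H$ on $n$ vertices. We may assume that $n$ is large.

Let $t=\lceil C_1n\ln k\rceil$, $s=tn$ and $\ell=C_1s$, where $C_1$ is a large absolute integer constant. Replace each vertex of $H$ by a copy of $G_N$. Replace each edge of $H$ by $t$ edges, called \emph{links}, between terminals of the two copies. Use each terminal at most once, following the cyclic order of a plane drawing of $H$. The resulting graph $H^*$ is planar, has polynomial size, and has maximum degree at most $\Delta$.

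The ratio $Z(H^*)/Z(G_N)^n$ is the probability that independent random colorings of the copies make all links proper. In the distribution of Lemma \ref{lem:terminals}, the links are independent given the phases. A link is proper with probability $\lambda=1-(1-p^2)/k\ge1/2$ if its two phases differ, and with probability $\lambda-p^2$ if they agree. The probability that all links are proper is therefore
\[ k^{-n}\lambda^{t|E(H)|}\Big(Z(H)+O\big(k^ne^{-p_0^2t}\big)\Big)+O\big(ns4^sN^2e^{-\ell}\big). \]
We have $|E(H)|\le3n$, and $Z(H)\ge1$ by the four color theorem. So for large $C_1$,
\begin{equation}\label{eq:reduction}
Z(H^*)=\big(1+O(e^{-n})\big)\,\big(Z(G_N)/k\big)^{|V(H)|}\,\lambda^{t|E(H)|}\,Z(H).
\end{equation}
The same formula holds, with the same gadget and the same $t$, when $H$ is replaced by a single edge $K_2$, for which $Z(K_2)=k(k-1)$.

Now estimate $Z(G_N)$, $Z(K_2^*)$ and $Z(H^*)$, each within a factor $1+n^{-2}$. The first two estimates determine $\lambda^t$ within a factor $1+O(n^{-2})$. Then \eqref{eq:reduction} determines $Z(H)$ within a factor $1+O(1/n)$.
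\end{proof}

\section{Concluding Remarks}

The exponent in Theorem \ref{thm:fast} grows with $k$, because each level removes only a small fraction of the blocks. It would be interesting to prove a bound $n^{O(1)}$ with an exponent independent of $k$, which would cover degrees that grow with $n$. The complete tree shows that this exponent would have to be at least $2-\eps-o(1)$ \cite{TVVY}.

The two theorems leave a window of width $o(k\ln k)$ around $\Delta=2k\ln k$. We do not know whether the square grid is extremal up to an additive $O(k)$. Finally, the factor $2$ reflects the fact that three vertices of a planar graph have at most two common neighbors. One may ask for the corresponding constant in other minor-closed classes, where larger sets of vertices can have many common neighbors.

\end{document}
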